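# Algebras of conformal blocks: finite generation in all types, and the Verlinde formula in characteristic p

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Moon and Yoo that the algebra of conformal blocks of any simple Lie algebra on any stable pointed curve is finitely generated. We also show that it is Gorenstein with rational singularities. For a general curve in characteristic p, we prove that the algebra is strongly F-regular and satisfies the Verlinde formula. This holds for every p if G = SL_N, and for p above a bound depending only on G otherwise. At torsion primes the Verlinde formula fails.

## 1. Results

Let G be a simple, simply connected group of rank r over an algebraically closed field k. Fix a Borel subgroup B = TU. Write P for the weight lattice, θ for the highest root, ρ for the half sum of the positive roots, and h for the dual Coxeter number. Put μ* = −w₀μ.

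Let X = (C; x₁,…,xₙ) be a stable pointed curve of genus g. Let Par(X) be the stack of G-bundles on C with B-reductions at the xᵢ. It is smooth and irreducible. A weight λ gives a line bundle Lᵢ(λ), associated with the character −λ at xᵢ.

For smooth C we have Pic Bun_G(C) = ℤL, where

L^{2h} = D := det RΓ(C, ad E)^{−1}.

This holds in every characteristic [LS, Fa]. For nodal C, let L be the product of the pullbacks of these generators from the components of the normalization. For a = (ℓ; λ₁,…,λₙ) in Λ = ℤ ⊕ Pⁿ, put L(a) = L^ℓ ⊗ ⨂ Lᵢ(λᵢ) and

$$A(X)=\bigoplus_{a\in\Lambda}H^0(\mathrm{Par}(X),L(a)).$$

Over ℂ this is the *algebra of conformal blocks* [LS, BF, BG, Ma]. Its graded pieces are the fibres of vector bundles on $\overline{\mathcal M}_{g,n}$, which form a sheaf of algebras 𝒜. Their ranks v_g(a) are given by the Verlinde formula [TUY, Ku]. They vanish unless ℓ ≥ 0 and each λᵢ is dominant with ⟨λᵢ, θ^∨⟩ ≤ ℓ. We call ℓ the *level*.

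### Previous results

Finite generation was proved by Belkale–Gibney for SL_N with n = 0 [BG], and by Moon–Yoo for SL_N with any n [MY]. Moon and Yoo conjectured it for all G [MY, Conjecture 1.4]. Wilson treated types A and C with n = 0 [Wi]. The best result, due to Zhang–Zhou [ZZ], covers the classical types. Moon and Yoo also list the Gorenstein property as open, apart from Manon's results for SL₂ and SL₃ on general curves.

In characteristic p, Mehta and Ramadas proved that moduli spaces of rank two parabolic bundles on a general curve are Frobenius split if p ≥ 5 [MR]. They conjectured this for all smooth curves. Sun and Zhou proved Frobenius splitting in rank N on a general curve for p > 3N [SZ2]. Other results concern the reductions of a fixed moduli space modulo large primes [Me, SZ1, WW, ZZ].

### New results

**Theorem A.** Let k = ℂ, with G and X arbitrary. Then A(X) is a finitely generated normal Gorenstein domain with rational singularities. The sheaf of algebras 𝒜 is finitely generated.

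Taking Proj 𝒜 for n = 0 extends the moduli spaces of semistable G-bundles to a flat projective family over $\overline{\mathcal M}_g$, now for every G. Its fibres are irreducible and have rational singularities.

In characteristic p, say that X *satisfies* (★) if A(X) is finitely generated and strongly F-regular, and dim A(X)_a = v_g(a) for all a. A *general* curve means one in a dense open subset of $\mathcal M_{g,n}\otimes\mathbb F_p$.

**Theorem B.** Let 2g − 2 + n > 0.

1. If G = SL_N, a general curve satisfies (★) in every characteristic p > 0.
2. For any G there is p₀(G), independent of g and n, such that a general curve satisfies (★) when p > p₀(G).
3. There is p₁(G,g,n) such that every smooth curve satisfies (★) when p > p₁(G,g,n).

**Corollary.** In these cases the projective moduli spaces of semistable parabolic G-bundles are globally F-regular, hence Frobenius split, for all parabolic weights.

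In particular, the Mehta–Ramadas theorem holds in every rank and every characteristic.

For other groups some primes must be excluded. Write θ^∨ = Σ cⱼαⱼ^∨.

**Theorem C.** Let X = (ℙ¹; 0,1,∞) and a = (cⱼ; ωⱼ, θ, ωⱼ*). Then A(X)_a ≅ Hom(ℤ/cⱼ, k). Hence the Verlinde formula fails in every characteristic dividing some cⱼ.

Such primes exist in all types except A and C. Our bounds p₀ and p₁ are not effective, and we do not prove the Mehta–Ramadas conjecture for special curves in small characteristic.

### Method

We use the key idea of Bao and Song [BS]. The coordinate ring of a symmetric space has a multiplicative good filtration whose graded pieces do not depend on the characteristic. Algebras obtained by truncating it can be controlled through their graded and Rees algebras.

We apply this to (G×G)/G, the space of gluings at a node, where the level provides the truncation. Over ℂ this gives Manon's degeneration [Ma]. In characteristic p it reduces every genus to the three-pointed line, whose algebra is itself a multi-Rees algebra. For smooth complex curves we follow the Fano strategy of [MY, ZZ], with a computation that is uniform in G.

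## 2. Preliminaries

We use the following facts about finitely generated domains over k.

**(C1)** Rational singularities (characteristic 0) and strong F-regularity (characteristic p) pass to tensor products, localizations and direct summands [Bo, HH1]. In an algebra graded by a lattice, the pieces with degrees in a given subgroup form a finitely generated direct summand.

**(C2)** Strongly F-regular implies F-rational, and the converse holds for Gorenstein rings. F-rational rings are normal and Cohen–Macaulay [HH2]. A factorial Cohen–Macaulay domain is Gorenstein.

**(C3)** Let c ≠ 0 and let R[1/c] be strongly F-regular. If some p^{−e}-linear map R → R, with e ≥ 1, sends c to 1, then R is strongly F-regular [HH1, Theorem 3.3].

For smooth X we have Pic Par(X) = Λ. Bounding the Harder–Narasimhan type gives an open substack of finite type whose complement has codimension at least two. This can be done uniformly in families. Let Y be the torus torsor Spec ⊕ₐ L(a) over this open substack. Then A(X) = Γ(Y, 𝒪).

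**Lemma 1.** For smooth X, the ring A(X) is factorial with fraction field k(Y). Every height one prime lies in the image of Y → Spec A(X).

*Proof.* The stack Y is smooth, and Pic Y = Pic Par(X)/Λ = 0. So each prime divisor Z of Y is the divisor of a function f_Z. A regular function is divisible by f_Z exactly when it vanishes on Z. Every nonzero rational function is a unit times a finite product of integer powers of the f_Z. All the claims follow. ∎

**Lemma 2.** Let O be a complete discrete valuation ring with uniformizer π, residue field k and fraction field K. Let X be a stable pointed curve over O with X_K smooth. Assume that X_k is smooth or has only rational components. After a finite extension of O, there is a torsion-free Λ-graded O-algebra M with

M ⊗ K = A(X_K) and M/πM ⊂ A(X_k).

If A(X_k)_a is finite-dimensional, then M_a is finite free. In particular dim A(X_K)_a ≤ dim A(X_k)_a.

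*Proof.* The relative stack Bun_G is smooth over O, and its special fibre is a principal prime divisor. After extending O, the bundle L is defined on the generic fibre. It extends by regularity, and the extension satisfies L^{2h} ≅ D.

To identify its restriction with L on the special fibre, it suffices that the Picard group there be torsion-free. This is known if X_k is smooth. Suppose instead that X_k has ν rational components and δ nodes. The bundles that are trivial on the normalization form the open substack [G^δ/G^ν]. This has trivial Picard group and only constant units. So the Picard group is freely generated by the prime divisors in its complement.

Put M_a = H⁰(Par(X), L(a)). A section on the generic fibre has a pole of finite order along the special fibre, so M ⊗ K = A(X_K). A section vanishing on the special fibre is divisible by π. Finally, M_a is π-adically separated, so it is finite when M_a/πM_a is. ∎

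**Lemma 3.** Let X be a family of smooth pointed curves over an integral scheme S of finite type over ℤ. Suppose that the algebra of the geometric generic fibre is finitely generated. After a dominant, generically finite base change, there is a finitely generated flat graded 𝒪_S-algebra R with R_s = A(X_s) for every geometric point s.

*Proof.* Work first over the geometric generic point. A reduced algebraic stack of finite type has a dense open substack which is a gerbe over a scheme. So by Lemma 1, a dense open Y° ⊂ Y is a gerbe over an open subset Z° of Z = Spec A. By Lemma 1 and Chevalley's theorem, the image of Y contains an open subset of Z whose complement has codimension at least two.

Spread out L, the isomorphism L^{2h} ≅ D, the algebra and the morphism Y → Z. After shrinking the base, Z = Spec R is flat with geometrically normal integral fibres, and both properties above hold in every fibre.

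A function φ on Y_s descends to Z°_s, so it is a rational function on Z_s. Suppose it had a pole at a codimension one point. That point is the image of a point of Y_s. There 1/φ would vanish while φ is regular, which is absurd. Hence φ ∈ R_s by normality. ∎

**Lemma 4.** Let char k = p and K = k((t)). Let M be an ℕ-graded k[[t]]-algebra with finite free graded pieces and M₀ = k[[t]]. If M/tM is finitely generated and F-rational, then so is $M\otimes\bar K$.

*Proof.* Finite generation follows from Nakayama's lemma in each degree. F-rationality deforms and localizes [HH2, Theorem 4.2]. So M is F-rational at its homogeneous maximal ideal, and M ⊗ K is F-rational at its vertex.

The same argument applies over every finite extension K′ of K. Thus a homogeneous system of parameters generates a tightly closed ideal in every M ⊗ K′. A tight closure relation over $\bar K$ is defined over some K′, so this ideal is also tightly closed over $\bar K$. This gives F-rationality at the vertex, and hence everywhere by the grading. ∎

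## 3. The filtration at the nodes

Let X_v be the components of the normalization of X, marked by the xᵢ and the preimages of the nodes. Let

S(X) ⊂ ⨂_v A(X_v)

be the sum of the graded pieces in which all levels are equal and the two weights at each node have the form μ, μ*. These degrees form a subgroup, so (C1) applies to S(X). Forgetting the weights at the nodes gives S(X) a Λ-grading.

**Proposition 5.** The algebra A(X) has an exhaustive multiplicative ℕ-filtration F, compatible with the Λ-grading, and an injection of algebras gr A(X) ↪ S(X). In characteristic zero this is an isomorphism.

*Proof.* Take the good filtration of [BS] in the group case, and put

$$F_m k[G]=\sum_{\langle\mu,2\rho^\vee\rangle\le m}k[G]_{\le\mu}.$$

Write H⁰(μ) = H⁰(G/B, L(μ)). This filtration is multiplicative. By [Gr], its associated graded (G×G)-algebra is ⊕_μ H⁰(μ) ⊗ H⁰(μ*), with the product given by multiplying sections.

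A bundle on C is a bundle on the normalization together with a gluing at each node. So the morphism q from Par(X) to the stack of bundles on the normalization, with flags at the xᵢ only, is affine. The sheaf q_*𝒪 is associated with the representation ⨂_{nodes} k[G]. Give it the tensor product filtration, twist by L(a), and take sections.

The filtration on sections is exhaustive, because membership in F_m can be tested on a quasi-compact dense open substack. Sections of the associated graded sheaf are sections of line bundles on the stack with additional flags above the nodes. They form S(X). Left exactness of H⁰ gives the injection. In characteristic zero the filtration of k[G] splits as a representation, so the injection is onto. ∎

## 4. Proof of Theorem A

Here k = ℂ.

**Proposition 6.** If X is smooth, then A(X) is finitely generated and has rational singularities.

*Proof.* If we add marked points, A(X) is the part of the new algebra with weight zero at the new points. By (C1), we may therefore assume that n is large.

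Identify weights and coweights using the form with (θ,θ) = 2, and put τ = ρ/h. Since (ρ,θ) = h − 1, we have 0 < α(τ) < 1 for all positive roots α. Choose d such that dτ is a cocharacter, and assume n ≥ 3d. Choose a Galois cover π: Ĉ → C, with group Γ, ramified exactly over the xᵢ with index d. Its genus is at least two.

We use the following results, valid for all G ([TW], [BaS], [Ku, Chapters 6–7]; see also [ZZ, §2.1]).

- Par(X) is isomorphic to the stack of Γ-equivariant G-bundles Ê on Ĉ of local type τ.
- The locus 𝒰 where Ê is semistable has a normal projective good moduli space M. This is a good quotient of a smooth variety by a reductive group.
- The stable locus is open and saturated, with finite automorphism groups. Its image in M is its coarse moduli space.

*Step 1: the anticanonical bundle.* Let ad_B E ⊂ ad E consist of the sections lying in the Borel subalgebra at each xᵢ. Then

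ω_Par^{−1} = det RΓ(C, ad_B E)^{−1} = D ⊗ ⨂ Lᵢ(2ρ).

The bundles ad Ê and π* ad E agree away from the ramification points. At such a point, with local coordinate z, they are the lattices

$$\mathfrak t[[z]]\oplus\bigoplus_\alpha z^{-d\alpha(\tau)}\mathfrak g_\alpha[[z]]\qquad\text{and}\qquad\mathfrak g[[z]].$$

Both are stable under the Iwahori group of changes of trivialization of E. Their relative determinant is a character of this group, so it is determined by its restriction to T. That restriction is Σ_α dα(τ)α = 2dρ, because Σ_α (α,ξ)α = 2hξ for all ξ.

In K₀(C), the class of π_*𝒪 is |Γ|[𝒪] plus a combination of points. As det ad E is trivial, we get det RΓ(π* ad E)^{−1} = D^{|Γ|}. There are |Γ|/d points over each xᵢ. Therefore

$$\det R\Gamma(\hat C,\operatorname{ad}\hat E)^{-1}\cong\omega_{\rm Par}^{-|\Gamma|}.\tag{1}$$

The forgetful morphism Par(X) → Bun_G(Ĉ) is affine, since the equivariant structures of given local type form a closed subscheme of a product of affine Isom schemes. So the induced map from M to the moduli space M_G(Ĉ) is affine. Since M is projective, the map is finite.

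A power of the determinant bundle descends to an ample bundle on M_G(Ĉ) [KNR]. By (1), a positive power of ω_Par^{−1} descends to an ample line bundle on M.

*Step 2: codimension.* Let 𝒰° be the open locus of stable objects with automorphism group Z(G). We claim that its complement in Par(X) has codimension at least two.

Every point of the complement has an equivariant reduction to a proper connected subgroup H of maximal rank such that V = Ê_H(𝔤/𝔥) has degree at most zero. For a non-stable point, H is a maximal parabolic subgroup. Otherwise there is a non-central automorphism of finite order. It gives a reduction to its centralizer H, which is connected because G is simply connected. In that case V is self-dual.

A generator of an inertia group acts through a semisimple element of H that is regular in G. This element lies in a maximal torus of H, whose Lie algebra is its whole fixed space in 𝔤. So it has no nonzero fixed vector in 𝔤/𝔥. Thus all parabolic weights of V are at least 1/d, and Riemann–Roch gives

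χ(C, (π_*V)^Γ) ≤ (1 − g − n/d) rk V ≤ −2.

The stack of equivariant H-bundles is representable over the stack of equivariant G-bundles. At the given reduction its dimension is dim Par(X) + χ(C, (π_*V)^Γ). Only countably many components occur, so the claim follows.

*Step 3: the Cox ring.* Let M° be the image of 𝒰°. Then 𝒰° → M° is a Z(G)-gerbe, and M° is smooth. The complement of M° contains no divisor. Indeed, a divisor is generically Cartier, so its preimage would contradict Step 2.

Thus Cl(M) is the subgroup of Λ on which Z(G) acts trivially. The other line bundles have no sections, so Cox(M) = A(X).

By Step 1, −K_M is ℚ-Cartier and ample. Reductive quotients of smooth varieties are of klt type [BGLM], so M is a klt Fano variety. A small ℚ-factorialization of M is of Fano type and has the same Cox ring. That ring is finitely generated [BCHM] and log terminal [GOST, Theorem 1.1]. In particular it has rational singularities. ∎

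Now let X be any stable curve. By Propositions 5 and 6 and (C1), gr A(X) is a finitely generated domain with rational singularities. So A(X) and its Rees algebra ⊕ F_mA(X)t^m are finitely generated domains.

The Rees algebra is flat over ℂ[t], with fibre gr A(X) at 0 and fibre A(X) elsewhere. By Elkik's deformation theorem [El], A(X) has a rational singularity at its vertex. The grading then gives rational singularities everywhere.

For smooth X, the ring A(X) is Gorenstein by Lemma 1 and (C2). By [St, Theorem 4.4], the Hilbert series determines whether a positively graded Cohen–Macaulay domain is Gorenstein. The Hilbert series for the level grading does not depend on X. So A(X) is Gorenstein for all stable X.

Finally, Lemma 3 and Noetherian induction bound the levels of generators uniformly over smooth complex curves of each given type. Only finitely many multidegrees occur below such a bound, and there are finitely many dual graphs of type (g,n). Gordan's lemma therefore gives a uniform bound for the generators of S(X), and hence of A(X). By Nakayama's lemma, 𝒜 is generated in bounded level. ∎

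## 5. The three-point algebra

Let k be arbitrary, and put A = A(ℙ¹; 0,1,∞). Put α₀ = −θ and c₀ = 1. For 0 ≤ i ≤ r, let uᵢ: 𝔾_a → G be the root subgroup of αᵢ. For nonzero f in k[G/U] = ⊕_μ H⁰(μ), define

εᵢ(f) = the degree of the polynomial s ↦ uᵢ(s)·f.

Then εᵢ(ff′) = εᵢ(f) + εᵢ(f′). Over ℂ, the following description corresponds to Walton's formula for fusion coefficients [FF].

**Proposition 7.** As a subalgebra of k[G/U][t₀,…,t_r],

$$A=\bigoplus_{m\in\mathbb N^{r+1}}\{f:\ \varepsilon_i(f)\le m_i\text{ for all }i\}\;t^m.$$

If f ∈ H⁰(μ) has T-weight γ, the degree of ft^m is a bijective linear function of (m,γ,μ), independent of k. Its level is Σ cᵢmᵢ.

*Proof.* Let 𝒬 be the stack of G-bundles on ℙ¹ with flags at 0 and ∞. By the Birkhoff decomposition (see [Fa]), its points correspond to the elements of the affine Weyl group, with codimension equal to length.

The open point is the trivial bundle with opposite flags, and its automorphism group is T. Its complement consists of prime divisors D₀,…,D_r. The class of Dᵢ is (cᵢ; ωᵢ, ωᵢ*), where ω₀ = 0. So every line bundle on the three-point stack is uniquely of the form

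𝒪(Σ mᵢDᵢ) ⊗ L_{(0)}(γ) ⊗ L_{(1)}(μ),

where the subscripts indicate the marked points 0 and 1.

Push this bundle forward to 𝒬. A section over the open point is a vector f ∈ H⁰(μ) of weight γ. It remains to compute its pole along each Dᵢ.

The affine flag variety at ∞ classifies bundles with a flag at ∞ and a trivialization over 𝔸¹ = Spec k[z]. Adding the standard flag at 0 maps it to 𝒬. Both L_{(0)}(γ) and the fibre of the G-bundle at 1 are trivialized on it.

Let o be the trivial bundle with flag B⁻ at ∞. Put ũᵢ(s) = uᵢ(s) for i ≥ 1, and ũ₀(s) = u₀(sz). The closure of {ũᵢ(s)o} is the i-th Schubert curve. It meets Dᵢ transversally at s = ∞, in the open stratum of Dᵢ.

The element ũᵢ(s) takes a value in U at z = 0, and equals uᵢ(s) at z = 1. So along this curve the section is uᵢ(s)·f. Its pole order is εᵢ(f). Taking tᵢ to be the equation of Dᵢ proves the proposition. ∎

**Proof of Theorem C.** The degree in question has γ = 0, μ = θ, mⱼ = 1, and mᵢ = 0 for i ≠ j.

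Since G is simply connected, 𝔤 is the Weyl module of highest weight θ. Thus H⁰(θ) = 𝔤*. Its zero weight space is Hom(Q^∨, k), where Q^∨ is the coroot lattice.

For nonzero φ in this space, the formula for the adjoint action of uᵢ(s) gives εᵢ(φ) = 0 if φ(αᵢ^∨) = 0, and εᵢ(φ) = 1 otherwise. By Proposition 7,

A_a = Hom(Q^∨/⟨αᵢ^∨ : 0 ≤ i ≤ r, i ≠ j⟩, k) = Hom(ℤ/cⱼ, k).

This is zero for k = ℂ, and one-dimensional if char k divides cⱼ. ∎

## 6. The group SL_N in every characteristic

**Proposition 8.** For G = SL_N and char k = p > 0, the curve (ℙ¹; 0,1,∞) satisfies (★).

### Step 1: finite generation

Let V₁, V₂ and Q_{x,j} be free modules of ranks N, 2N and j, for x ∈ {0,1,∞} and 1 ≤ j < N. Let Z be the affine scheme over ℤ parametrizing:

- a pencil α: V₁ ⊗ 𝒪(−1) → V₂ ⊗ 𝒪 on ℙ¹;
- three chains of linear maps V₂ → Q_{x,N−1} → ⋯ → Q_{x,1}, whose first maps β_x satisfy β_xα_x = 0.

Let Z° be the smooth open subset where α is injective at every point and all maps in the chains are surjective. We claim that over any field its complement has dimension at most dim Z° − 2.

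Put b_x = dim ker α_x and b = Σ b_x. Let e be the dimension of the intersection of the three kernels. If b > 0, the triples of kernels form a family of dimension at most

e(N − e) + Σ (b_x − e)(N − b_x) ≤ N(b − 2e) − 1.

Each triple imposes 2N(b − e) independent linear conditions on the pencil. So these pencils have codimension at least Nb + 1. The dimension of the space of maps β_x rises by (N − 1)b. The net loss is at least b + 1 ≥ 2.

When b = 0, failure of injectivity at another point has codimension at least N. Failure of surjectivity of a map in a chain has codimension two. This proves the claim.

It follows that Z is a complete intersection, flat over ℤ, with normal integral fibres.

On Z°, put E = (coker α)(−1). By the Beilinson resolution, this gives exactly the bundles of rank N and degree zero with H¹(E) = 0, and V₁ = H⁰(E). The omitted bundles have codimension at least two. The chains give quotient flags.

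Trivializing det V₁, det V₂ and the det Q_{x,j} amounts to trivializing det E and a basis of line bundles for Λ. Consequently, over any field,

A = k[Z]^H, where H = SL(V₁) × SL(V₂) × ∏ SL(Q_{x,j}).

So A is finitely generated.

Let O be the ring of Witt vectors of k, with fraction field K, and put R = O[Z]^H. By geometric reductivity over O [Se], the algebra R is finitely generated, and A is finite over its subring $\bar R=R/pR$. The ring R ⊗ K is the three-point algebra over K, so $\dim\bar R_a=v_0(a)$.

Fix μ and γ, and take all mᵢ large. By Proposition 7, the corresponding piece of A is a full weight space of H⁰(μ). Its dimension is independent of the field, so it lies in $\bar R$. These pieces generate the fraction field of A. Thus $\bar R\subset A$ is finite and birational.

### Step 2: the canonical module

This step also applies in characteristic zero. By Proposition 7, A[1/t₀⋯t_r] = k[G/U][t₀^{±1},…,t_r^{±1}]. Each tᵢA is a prime ideal, with valuation ft^m ↦ mᵢ − εᵢ(f).

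Let η be a G-invariant volume form on G/U, and put

Ω = t₀⋯t_r · dt₀ ∧ ⋯ ∧ dt_r ∧ η.

Fix i. A suitable big cell of G/U is a product 𝔸¹ × Z′, on which uᵢ acts by translating the coordinate y on 𝔸¹. There εᵢ = deg_y and η = dy ∧ η′, with η′ a form on Z′.

The valuation of tᵢA is the order along tᵢ = 0 in the chart where y is replaced by y′ = tᵢy. Since tᵢ dtᵢ ∧ dy = dtᵢ ∧ dy′, the form Ω has neither a zero nor a pole there.

The complement of G/U in Spec k[G/U] has codimension at least two. So Ω generates the canonical module of the normal ring A. Its level is 2Σcᵢ = 2h in every characteristic.

### Step 3: strong F-regularity

Let Tr: A → A be the p^{−1}-linear map corresponding to Ω^{1−p}. For γ in the Weyl orbit of a fundamental weight, let P_γ be the extremal vector of weight γ in the corresponding fundamental summand of k[G/U]. Then εᵢ(P_γ) = max(0, −⟨γ, αᵢ^∨⟩).

For w in the Weyl group, put

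$$\sigma_w=\prod_{j=1}^rP_{w\omega_j}P_{-w\omega_j},\qquad s_w=\sigma_w\,t_0^2\cdots t_r^2.$$

For fixed i, the nonzero numbers ⟨wωⱼ, αᵢ^∨⟩ all have the same sign. Hence

$$\varepsilon_i(\sigma_w)=|\langle w\rho,\alpha_i^\vee\rangle|.\tag{2}$$

As an anticanonical section on G/B, σ_w defines the Schubert divisors of two opposite Borel subgroups. Its (p−1)-st power is a Frobenius splitting, up to a nonzero scalar [BK, Theorem 2.3.1].

The variety G/U × 𝔾_m^{r+1} is a torus bundle over G/B. On it, s_wΩ^{−1} is the product of this section and the invariant anticanonical section of the torus. Therefore

$$\operatorname{Tr}(s_w^{\,p-1})\in k^\times.\tag{3}$$

First take w = 1. By (2), s₁ lies in A[1/t₀] and is divisible there by t₁⋯t_r. Inverting it gives the regular ring k[G/U][1/σ₁][t₀^{±1},…,t_r^{±1}]. By (3), the map f ↦ Tr(s₁^{p−2}f) sends s₁ to a unit. So A[1/t₀] is strongly F-regular by (C3).

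Next choose w such that, modulo constant vectors,

wρ = (1, 3, 5, …, 6, 4, 2).

This lists the odd numbers up to N in increasing order, then the even numbers in decreasing order. Adjacent entries differ by at most two, and the first and last entries differ by one.

By (2) and Proposition 7, s_w ∈ t₀A. So f ↦ Tr(s_w^{p−1}f/t₀) maps A to A, and it sends t₀ to a unit. By (C3), A is strongly F-regular.

### Step 4: the Verlinde formula

We use big Cohen–Macaulay algebras, in the spirit of Ma–Schwede [MaS]. Grade all rings by level, and put d = dim A. Choose homogeneous y₁,…,y_d ∈ R lifting a system of parameters of $\bar R$. Write H^d for local cohomology with respect to these elements.

Since $\bar R\subset A$ is finite and birational, H^d(R) → H^d(A) is surjective. We claim that it kills p-power torsion.

A torsion class can be written as [f/(y₁⋯y_d)^e], with p^b f ∈ I := (y₁^e,…,y_d^e) for some b. By [An], the completion of R at its homogeneous maximal ideal has a balanced big Cohen–Macaulay algebra ℬ. The sequence y₁^e,…,y_d^e, p is regular on ℬ, so f ∈ Iℬ.

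Now ℬ/pℬ is a big Cohen–Macaulay algebra over the completion of $\bar R$. This completion is a domain, because $\bar R$ is a positively graded domain. Over a complete local domain of characteristic p, the contraction of an ideal from such an algebra lies in its tight closure [Ho, Theorem 11.1].

Hence the image of f lies in the tight closure of I in the completion of A. By Step 3 it lies in IA. This proves the claim.

The graded pieces of H^d(R) are finite O-modules. The claim therefore gives

dim_k H^d(A)_j ≤ dim_K H^d(R ⊗ K)_j for all j.

By local duality and Step 2, this says that dim A_ℓ ≤ dim (R ⊗ K)_ℓ for every level ℓ. The right side equals $\dim\bar R_\ell$. Thus $A=\bar R$, and Proposition 8 follows. ∎

## 7. Proof of Theorem B

**Proposition 9.** Let G be arbitrary. If (ℙ¹; 0,1,∞) satisfies (★) over $k=\overline{\mathbb F}_p$, then a general curve of every type (g,n) satisfies (★) in characteristic p.

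*Proof.* Let X₀ be a stable curve whose normalized components are all three-pointed lines. By (C1), S(X₀) is finitely generated and strongly F-regular. By hypothesis it has the same Hilbert function as over ℂ. Proposition 5 over ℂ therefore gives dim S(X₀)_a = v_g(a).

Choose a smoothing X of X₀ over k[[t]] whose generic point maps to the generic point of $\mathcal M_{g,n}$. To do so, substitute algebraically independent power series for étale local coordinates at X₀. With K = k((t)), we have

v_g(a) ≤ dim A(X_K)_a ≤ dim A(X₀)_a ≤ dim S(X₀)_a = v_g(a).

The first inequality is Lemma 2 for a lift of $X_{\bar K}$ to characteristic zero. The second is Lemma 2 for the smoothing. The third is Proposition 5.

So equality holds throughout. Hence gr A(X₀) = S(X₀), and the algebra M of Lemma 2 satisfies M/tM = A(X₀).

Apply Lemma 4 to the Rees algebra of A(X₀), extended to k[[t]] and graded by level. It shows that A(X₀) is finitely generated and F-rational after a field extension, and both properties descend. Now apply Lemma 4 to M. It shows that $A(X_{\bar K})$ is finitely generated and F-rational. By Lemma 1 and (C2), this ring is strongly F-regular. Thus the geometric generic curve satisfies (★).

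Lemma 3 spreads finite generation and the Hilbert function to a dense open set. On the geometric generic fibre, choose c ≠ 0 whose non-vanishing locus is smooth, and a p^{−e}-linear map sending c to 1. This is a homomorphism of finite modules for the relative Frobenius, so it also spreads out after a generically finite base change. By (C3), the fibres over a dense open set are strongly F-regular. ∎

Part 1 of Theorem B follows from Propositions 8 and 9.

For part 3, take a scheme of finite type over ℤ covering $\mathcal M_{g,n}$. Consider the closure of the set of points of positive characteristic where (★) fails. Suppose that a component S of this closure dominates Spec ℤ.

By Theorem A, the algebra of its geometric generic curve is finitely generated with rational singularities. Apply Lemma 3 to S. Flatness gives the Verlinde formula on all fibres of the resulting family. Rational singularities have F-rational type [Ha, MS], so after shrinking S all closed fibres are F-rational.

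Every non-closed point of characteristic p is the image of the generic point under a map $\operatorname{Spec}\overline{\mathbb F}_p[[t]]\to S$. By Lemma 4, its geometric fibre is F-rational too. Lemma 1 and (C2) now give (★) at all points of positive characteristic in a dense open subset of the component. This contradicts the choice of S.

So the failures lie over finitely many primes, which proves part 3. Part 2 follows from Proposition 9, with p₀(G) = p₁(G,0,3). ∎

**Proof of the Corollary.** A nonempty moduli space M receives a morphism q: 𝒰 → M from an open substack of Par(X), with q_*𝒪 = 𝒪. For partial flags, take the preimage of the semistable locus. We may assume dim M > 0.

By Lemma 1, the divisorial part of the complement of 𝒰 has a homogeneous equation f. An ample bundle on M pulls back to L(a) for some a ≠ 0. Its section ring is ⊕_{m∈ℤ} A(X)[1/f]_{ma}, which is strongly F-regular by (C1). Hence M is globally F-regular [Sm]. ∎

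Vector bundles with any fixed determinant are covered as well. Add a marked point, make Hecke modifications there to reach degree zero, and twist by a line bundle to make the determinant trivial.
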